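\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bX}{\bm{X}}
\newcommand{\balpha}{\bm{\alpha}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
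\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\avg}{\frac1N\sum_{i=1}^N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[MFG with local interactions]{Mean field games with local interactions: convergence at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stochastic differential games with $N$ players, each of whom interacts only with the players lying within a distance $\eps_N\to0$. Closed-loop Nash equilibria were known to converge to a mean field game with local coupling when $\eps_N$ is a small negative power of $\log N$. For Hamiltonians which are Lipschitz in the momentum, we prove (i) that for every sequence $\eps_N\to0$, and without monotonicity or separability, all limit points solve a local mean field game whose Hamiltonian is a Poisson average of the microscopic one, and (ii) that in the monotone separable case the error is algebraic down to the scale $\eps_N=N^{-1/d}$. In dimension $d\geq3$ the error is $O(\eps_N)$, which is optimal for the values.
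\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

This paper concerns the large population limit of games in which a player is affected only by its close neighbors. Many of the standard mean field games, such as those describing crowd aversion or congestion, are local: the cost depends on the value of the population density at the position of the player. To our knowledge, such models have been derived from closed-loop Nash equilibria only when the radius of interaction shrinks logarithmically \cite{Car}, so that each player still interacts with $N^{1-o(1)}$ others. Here we remove all restrictions on the radius. Our starting point is an $H^{-1}$ computation which Cardaliaguet, Jackson and Souganidis \cite{CJS} used to prove a comparison principle in mean field control.

\subsection{Problem statement.}
Let $B$ be the open unit ball of $\R^d$, let $\eps\in(0,1/4]$ be the radius of interaction, and set
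\[
\lambda=N\eps^d .
\]
Thus $\lambda$ is the order of magnitude of the number of neighbors of a player. In the configuration $\bx\in(\T^d)^N$, the neighborhood of player $i$ is described by the measure on $B$
\[
\omega^i(\bx)=\frac1\lambda\sum_{j\neq i}1_{|x^j-x^i|<\eps}\,\delta_{(x^j-x^i)/\eps}.
\]
The data are an initial density $m_0$, a terminal cost $G$, and a Hamiltonian $H(x,p,\omega)$ which is convex in $p$ and satisfies $|D_pH|\leq R$. The running cost is
\[
L(x,a,\omega)=\sup_{p\in\R^d}\big\{-a\cdot p-H(x,p,\omega)\big\}\in(-\infty,+\infty],
\]
and it is infinite when $|a|>R$. The precise hypotheses are listed in Section \ref{sec.prelim}.

A \emph{strategy} is a progressively measurable function of the paths of all the players, with values in $\{|a|\leq R\}$. A profile $\balpha=(\alpha^1,\dots,\alpha^N)$ of strategies determines, by Girsanov's theorem, a unique law $\bP^{\balpha}$ under which
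\[
dX^i_t=\alpha^i_t\,dt+\sqrt2\,dW^i_t,\qquad \bX_0\sim m_0^{\otimes N},
\]
for independent Brownian motions $W^i$. With $\omega^i_t=\omega^i(\bX_t)$, player $i$ pays
\begin{equation}\label{cost}
J^i(\balpha)=\E^{\balpha}\bigg[\int_0^TL(X^i_t,\alpha^i_t,\omega^i_t)\,dt+G(X^i_T)\bigg].
\end{equation}
We call $\balpha$ a \emph{$\delta$-Nash equilibrium} if
\[
\avg\Big(J^i(\balpha)-\inf_\beta J^i(\beta,\balpha^{-i})\Big)\leq\delta .
\]
The strategies are in closed loop, so the other players react to a deviation. The main example, with $\delta=0$, is $\alpha^i_t=-D_pH(X^i_t,D_{x^i}v^i(t,\bX_t),\omega^i_t)$, where $(v^1,\dots,v^N)$ is a strong solution of the Nash system
\begin{equation}\label{nash}\tag{$\text{Nash}_N$}
\begin{cases}
\displaystyle-\partial_tv^i-\sum_{j}\Delta_{x^j}v^i+H(x^i,D_{x^i}v^i,\omega^i)+\sum_{j\neq i}D_pH(x^j,D_{x^j}v^j,\omega^j)\cdot D_{x^j}v^i=0,\\
v^i(T,\bx)=G(x^i).
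\end{cases}
\end{equation}
The problem is to identify the limit of $m^N_t=\frac1N\sum_i\delta_{X^i_t}$ when $N\to\infty$ and $\eps\to0$ simultaneously.

Near a point where the density is $r$, one expects the players to form a Poisson process. This suggests the effective Hamiltonian
\begin{equation}\label{poissonavg}
H_\lambda(x,p,r)=\E\big[H(x,p,\lambda^{-1}\Pi_{\lambda r})\big],\qquad r\geq0,
\end{equation}
where $\Pi_a$ is a Poisson point process on $B$ with intensity $a\,dz$. The subscript $\lambda$ has the same meaning for any other function of $\omega$. If $H_\lambda$ converges to $\ov H$, the expected limit is
\begin{equation}\label{mfg}\tag{MFG}
\begin{cases}
-\partial_tu-\Delta u+\ov H\big(x,Du,m_t(x)\big)=0,& u(T,\cdot)=G,\\
\partial_tm-\Delta m-\dv\big(m\,D_p\ov H(x,Du,m_t(x))\big)=0,& m|_{t=0}=m_0.
\end{cases}
\end{equation}
The most familiar case is $H=\mathsf H(x,p,\int\xi\,d\omega)$, with $\xi$ a bounded probability density on $B$. Then $\ov H=\mathsf H$ when $\lambda\to\infty$. When $\lambda$ stays bounded, $\ov H$ differs in general from $\mathsf H$.

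\subsection{The main results.}
In the absence of uniqueness the limit of $m^N$ may be random, and the first equation of \eqref{mfg} must then be solved conditionally on the past of $m$. This leads to the weak solutions of Definition \ref{def.weak}. A deterministic weak solution is a solution of \eqref{mfg} in the usual sense.

\begin{theorem}[Convergence]\label{thm.conv}
Assume \eqref{A1} and \eqref{A2}. Let $\eps_N\to0$ and $\delta_N\to0$, and let $\balpha^N$ be a $\delta_N$-Nash equilibrium of the game with $N$ players and radius $\eps_N$. Suppose that $H_{\lambda_N}\to\ov H$ locally uniformly, which is always true along a subsequence. Then the laws of $m^N$ are tight in $C([0,T];\mathcal P(\T^d))$, and every limit point is a weak solution of \eqref{mfg}. Along the corresponding subsequence, $\frac1N\sum_iJ^i(\balpha^N)\to\int u_0\,m_0\,dx$.
\end{theorem}

No relation between $N$ and $\eps_N$ is imposed, and Hamiltonians with congestion are allowed. The limit is unique under the condition of Lasry and Lions: for all $x,p,p'$ and all $r\neq r'$,
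\begin{equation}\label{LL}
\big(rD_p\ov H(x,p,r)-r'D_p\ov H(x,p',r')\big)\cdot(p-p')>\big(\ov H(x,p,r)-\ov H(x,p',r')\big)(r-r').
\end{equation}

\begin{theorem}[The monotone case]\label{thm.unique}
In the setting of Theorem \ref{thm.conv}, assume \eqref{LL}. Then \eqref{mfg} has exactly one weak solution $m$, this solution is deterministic, and $\E\sup_{t\leq T}{\bf d}_1(m^N_t,m_t)\to0$.
\end{theorem}

The last result is quantitative. Suppose that $H=H_0(x,p)-F(x,\omega)$, where $H_0$ and $F$ both satisfy \eqref{A1}. Let $f(x,r)$ be nondecreasing in $r$, with
\begin{equation}\label{fass}
|f(x,0)|\leq C_f,\qquad|f(x,r)-f(x',r')|\leq C_f\big((1+r)|x-x'|+|r-r'|\big),
\end{equation}
and set
\[
\eta=\sup_{x,r}\frac{|F_\lambda(x,r)-f(x,r)|}{1+r}.
\]
Let $(u,m)$ solve \eqref{mfg} with $\ov H=H_0-f$, and let $b=-D_pH_0(x,Du)$ be the optimal feedback. We denote by $V^i$ the conditional expectation, given $\bX_0$, of the bracket in \eqref{cost}. For the Nash system, $V^i=v^i(0,\bX_0)$.

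\begin{theorem}[Rate of convergence]\label{thm.rate}
Assume the above and \eqref{A2}, and let $\vartheta>0$. There is a constant $C$ such that, whenever $\eps\geq N^{-1/d}$ and $\delta\leq1$, every $\delta$-Nash equilibrium satisfies
\[
\bigg(\avg\E\int_0^T|\alpha^i_t-b(t,X^i_t)|^2dt\bigg)^{1/2}+\avg\E\big|V^i-u(0,X^i_0)\big|\leq C\big(\sqrt\delta+\eps+\eps^{d/2-\vartheta}+\eta\big).
\]
In particular, for $d\geq3$ the left-hand side is at most $C(\sqrt\delta+\eps+\eta)$.
\end{theorem}

We describe two special cases, for exact equilibria and $d\geq3$.

First, let $F=f(x,\int\xi\,d\omega)$. The variable $\lambda^{-1}\int\xi\,d\Pi_{\lambda r}$ has mean $r$ and variance $r\|\xi\|_2^2/\lambda$. Hence $\eta\leq C\lambda^{-1/2}$, and $\eta\leq C/\lambda$ if $\partial_rf$ is Lipschitz in $r$. In the latter case the error is
\[
O\big(\eps+(N\eps^d)^{-1}\big).
\]
The same computation applies to the doubly mollified coupling of \cite{Car}.

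Second, if $F$ is nondecreasing in $\omega$, we may take $f=F_\lambda$ and $\eta=0$. For instance, let each player pay at unit rate whenever somebody else is within distance $N^{-1/d}$, so that $F=\min\{\omega(B),1\}$. The equilibria then converge, at the rate $N^{-1/d}$, to the game with coupling $f(r)=1-e^{-|B|r}$.

Example \ref{ex.rate} shows that the term $\eps$ in the estimate of the values cannot be improved. We do not claim optimality when $d\leq2$. The bound on $D_pH$, which is also assumed in \cite{Car,CDLL}, cannot be dropped: by Example \ref{ex.folk}, Theorem \ref{thm.conv} fails for $H=|p|^2-\omega(B)$. That example uses approximate equilibria, and we do not know whether the exact equilibria of that game converge.

\subsection{Ideas of the proof.}
A local cost is not weakly continuous, so we need strong convergence of densities. On the other hand, nothing is known about the equilibrium controls except that they are bounded. The comparison principle of \cite{CJS} overcomes a similar lack of regularity by measuring the distance between two densities in $H^{-1}$. The Laplacian then produces the square of their $L^2$ distance, with a favorable sign, and this absorbs the first-order terms without differentiating them.

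We run this computation along the trajectories of the game, and we keep the $L^2$ term as the conclusion. It shows that a slightly mollified empirical measure is close in $L^2$ to an exact solution of a Fokker-Planck equation with a random bounded drift (Proposition \ref{prop.H}). Such solutions lie in a fixed compact set of continuous functions. The estimate also holds when each player is weighted by the Girsanov density of a deviation. These weighted measures were introduced by Lacker \cite{Lac}, and they allow us to test the Nash property without knowing how the other players react.

The mollification takes place at a scale $\sqrt h$ much larger than $\eps$. To connect the two scales, we replace the cost at time $s$ by its conditional expectation at time $s-h$. Over so short an interval bounded controls have little effect, the players are almost independent, and a Poisson approximation produces \eqref{poissonavg}.

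For Theorem \ref{thm.rate} we compare instead with independent players who use the feedback $b$. The errors then become quadratic in the distance to the mean field equilibrium. This lets us take for $h$ a very small power of $\eps$, and use monotonicity only at that nearly macroscopic scale. The master equation, whose constants impose the logarithmic scale in \cite{Car}, is never used.

\subsection{Related literature.}
Mean field games were introduced in \cite{LL,HMC}; see \cite{AP} for models with congestion. For smoothing monotone couplings, the convergence of the Nash system was proved by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} by means of the master equation. Further quantitative results for nonlocal couplings can be found in \cite{MZ,PT,CJR}. Without monotonicity, Lacker \cite{Lac} showed that closed-loop equilibria converge to weak equilibria, and this was extended in \cite{LLF,Dje}. These papers require the costs to be continuous for the weak or a Wasserstein topology. Several of them allow a common noise, which we do not consider.

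The closest work is that of Cardaliaguet \cite{Car}. It treats the Nash system for a separable Lipschitz Hamiltonian and a smooth monotone local coupling, mollified at the scale $(\log N)^{-\beta}$ with $\beta$ small. Flandoli, Ghio and Livieri \cite{FGL} allow certain polynomial scales, but they address the converse question of building approximate equilibria from a solution of \eqref{mfg}. We know of no earlier convergence theorem for closed-loop equilibria at a polynomial scale or with local congestion.

Several of our tools are classical. Negative norms were used for Hamilton-Jacobi equations before \cite{CJS}, for instance in \cite{GS}. Energy estimates for mollified empirical measures go back to Oelschl\"ager \cite{Oel}. The replacement of a local observable by its equilibrium average is the basic step in the theory of hydrodynamic limits \cite{GPV}, and the Poisson coupling we use is that of Le Cam \cite{LeC}.

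\subsection*{Organization of the paper.}
Section \ref{sec.prelim} contains the hypotheses and some basic bounds. The $H^{-1}$ estimate is proved in Section \ref{sec.H} and the Poisson replacement in Section \ref{sec.local}. Theorems \ref{thm.conv} and \ref{thm.unique} are proved in Section \ref{sec.limit}. Section \ref{sec.rate} contains the proof of Theorem \ref{thm.rate} and the two examples.

\section{Notation, preliminaries, and assumptions.}\label{sec.prelim}

\subsection{Notation.}
We write $|\omega|$ for the total variation norm, ${\bf d}_1$ for the $1$-Wasserstein distance, and $\cC=C([0,T];\mathcal P(\T^d))$. The filtration of $\bX$ is $(\cF_t)$. The symbol $\iint$ denotes integration over $[0,T]\times\T^d$. For a function $w$ on $\T^d$ we set $w^*=(1-\Delta)^{-1}w$ and
\[
\|w\|_{-1}^2=\int ww^*=\|w^*\|_2^2+\|Dw^*\|_2^2.
\]

Let $g_\tau$ be the kernel of $P_\tau=e^{\tau\Delta}$ on the torus. We write $k_\tau$ for $g_{c\tau}$, where the constant $c\geq1$ may increase from line to line. This is harmless, since $g_{c\tau}\leq(c'/c)^{d/2}g_{c'\tau}$ for $c\leq c'$. For $\tau$ in a bounded interval and $|z-y|\leq\sqrt\tau$, we have
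\begin{equation}\label{gauss}
k_\tau\leq C\tau^{-d/2},\qquad \eps^{-d}1_{B_\eps}*k_\tau\leq Ck_{\tau\vee\eps^2},\qquad k_\tau(x-z)\leq Ck_\tau(x-y).
\end{equation}
Constants never depend on $N$, $\eps$, $\delta$ or the strategies.

\subsection{Assumptions.}
The Hamiltonian is a Borel function of $x\in\T^d$, $p\in\R^d$ and a finite nonnegative measure $\omega$ on $B$. It may depend on $N$ and $\eps$, provided that the constants below do not. We assume that
\begin{equation}\label{A1}
\begin{cases}
H\text{ is convex and differentiable in }p,\quad|D_pH|\leq R,\quad|H(x,0,0)|\leq R,\\[1mm]
\text{and for each $K$ there is $C_K$ such that, for $|p|,|p'|\leq K$ and $\Psi\in\{H,D_pH\}$,}\\[1mm]
\quad|\Psi(x,p,\omega)-\Psi(x',p',\omega')|\leq C_K\big((1+|\omega|)|x-x'|+|p-p'|+|\omega-\omega'|\big),
\end{cases}
\end{equation}
and that
\begin{equation}\label{A2}
G\in C^3(\T^d)\quad\text{and}\quad m_0\text{ is a Lipschitz probability density.}
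\end{equation}
Poisson processes can be coupled so that $\E|\lambda^{-1}\Pi_{\lambda r}-\lambda^{-1}\Pi_{\lambda r'}|=|B||r-r'|$. A function which is Lipschitz in $\omega$ therefore has a Poisson average which is Lipschitz in $r$, uniformly in $\lambda$. In particular $H_\lambda$ and $D_pH_\lambda=(D_pH)_\lambda$ are locally Lipschitz, uniformly in $\lambda$. This gives the compactness asserted in Theorem \ref{thm.conv}, and shows that $H_{\lambda_N}\to\ov H$ implies $D_pH_{\lambda_N}\to D_p\ov H$ locally uniformly.

\subsection{Fokker-Planck equations with bounded drift.}

\begin{lemma}\label{lem.FP}
Let $(\mu_t)_{t\leq T}$ be a weakly continuous curve of probability measures on $\T^n$ such that $\partial_t\mu=\Delta\mu-\dv S$ with $|S_t|\leq R\mu_t$. Then $\|\mu_t\|_\infty\leq C(n,R,T)\|\mu_0\|_\infty$.
\end{lemma}

\begin{proof}
Duhamel's formula and the bound $|Dg_\tau|\leq C\tau^{-1/2}g_{2\tau}$ give
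\[
\mu_t\leq\|\mu_0\|_\infty+C\int_0^t(t-s)^{-1/2}g_{2(t-s)}*\mu_s\,ds.
\]
Iterating $l$ times, we find, with constants independent of $l$,
\[
\mu_t\leq C\|\mu_0\|_\infty+\frac{C^l}{\Gamma(l/2)}\int_0^t(t-s)^{l/2-1}g_{2(t-s)}*\mu_s\,ds.
\]
Since $\mu_s$ has mass one, the last term tends to zero uniformly as $l\to\infty$.
\end{proof}

Let $\cK$ be the set of curves as in Lemma \ref{lem.FP} with $n=d$ and $\mu_0=m_0$. By the lemma and Duhamel's formula, $\cK$ is bounded in a H\"older space. It is thus a compact convex subset of $C([0,T]\times\T^d)$, and on $\cK$ the uniform topology agrees with that of $\cC$. For each Borel drift $\beta$ with $|\beta|\leq R$, exactly one element of $\cK$ solves the equation with $S=\beta\mu$. We denote it by $\mu[\beta]$. It is given by Picard iteration in Duhamel's formula, so it is adapted when $\beta$ is a progressively measurable random field.

Suppose now that $b$ is H\"older continuous in $(t,x)$ and Lipschitz in $x$. Let $\pi_{t,s}(x,y)$ be the transition density of the diffusion with generator $\Delta+b\cdot D$. With $\tau=s-t$, the classical parametrix estimates (see \cite{MPZ}) read
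\begin{equation}\label{kernel}
\pi_{t,s}(x,y)+\sqrt\tau\,|D_x\pi_{t,s}(x,y)|+\sqrt\tau\,|D_y\pi_{t,s}(x,y)|\leq Ck_\tau(x-y).
\end{equation}
The constants depend only on $d$, $T$ and $\sup_t\|b(t,\cdot)\|_{W^{1,\infty}}$.

\subsection{Unilateral deviations.}\label{subsec.dev}
Fix a profile $\balpha$ and strategies $\beta^1,\dots,\beta^N$. Write $\bP=\bP^{\balpha}$, and let $\bP^i$ be the law associated with $(\beta^i,\balpha^{-i})$. The density $\zeta^i_t$ of $\bP^i$ with respect to $\bP$ on $\cF_t$ solves
\[
d\zeta^i_t=2^{-1/2}\zeta^i_t(\beta^i_t-\alpha^i_t)\cdot dW^i_t,\qquad\zeta^i_0=1.
\]
Following \cite{Lac}, we set
\[
\nu^N_t=\avg\zeta^i_t\,\delta_{X^i_t},\qquad S^N_t=\avg\zeta^i_t\beta^i_t\,\delta_{X^i_t}.
\]
The choice $\beta^i=\alpha^i$ gives $\nu^N=m^N$. For $\varphi\in C^{1,2}$, It\^o's formula yields
\begin{equation}\label{ito}
\begin{split}
d\int\varphi\,d\nu^N_t&=\Big(\int(\partial_t+\Delta)\varphi\,d\nu^N_t+\int D\varphi\cdot dS^N_t\Big)dt\\
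&\quad+\avg\zeta^i_t\Big(\sqrt2D\varphi(t,X^i_t)+2^{-1/2}\varphi(t,X^i_t)(\beta^i_t-\alpha^i_t)\Big)\cdot dW^i_t.
\end{split}
\end{equation}

\begin{lemma}\label{lem.moments}
For distinct indices $i_1,\dots,i_n$, exponents $a_1,\dots,a_n\geq0$ and $\varphi\geq0$,
\begin{equation}\label{marg}
\E\Big[\prod_{l=1}^n(\zeta^{i_l}_t)^{a_l}\,\varphi(X^{i_1}_t,\dots,X^{i_n}_t)\Big]\leq C_{n,a}\int_{(\T^d)^n}\varphi .
\end{equation}
If moreover $\lambda\geq1$, then the random variables
\[
(k_\sigma*m^N_t)(y),\qquad(k_\sigma*m^N_t)(X^i_t),\qquad\frac1N\sum_j(\zeta^j_t)^2k_\sigma(X^j_t-y)
\]
have moments of every order, bounded uniformly in $t$, $y$, $i$ and $\sigma\geq\eps^2/2$.
\end{lemma}

\begin{proof}
Up to a bounded factor, the product in \eqref{marg} is the density of a law under which $X^{i_l}$ has the bounded drift $\alpha^{i_l}+a_l(\beta^{i_l}-\alpha^{i_l})$. Under this law, Lemma \ref{lem.FP} applies to the distribution of $(X^{i_1}_t,\dots,X^{i_n}_t)$. This proves \eqref{marg}.

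For the second claim, expand the $n$-th power of the sum. Each repetition of an index, and each occurrence of the index $i$ in the second variable, costs a factor $\|k_\sigma\|_\infty/N\leq C$. The remaining terms have distinct indices and are bounded by \eqref{marg}.
\end{proof}

\section{The $H^{-1}$ comparison estimate.}\label{sec.H}

We keep the notation of Subsection \ref{subsec.dev}. In Sections \ref{sec.H}, \ref{sec.local} and \ref{sec.limit} we take
\begin{equation}\label{hdef}
h=\max\{\eps,N^{-1/d}\},\qquad\text{so that}\qquad\frac{\eps}{\sqrt h}\leq\sqrt h,\qquad\frac1{Nh^{d/2}}\leq\sqrt h.
\end{equation}
The random field $\wt\beta=P_hS^N/P_h\nu^N$ is bounded by $R$. We can therefore define
\[
\wt\nu^N=\mu[\wt\beta]\in\cK .
\]
When $\beta^i=\alpha^i$ for all $i$, we write $\wt m^N$ in place of $\wt\nu^N$. No modulus of continuity for $\wt\beta$ is available uniformly in $N$, and the next result does not need one.

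\begin{proposition}\label{prop.H}
For all profiles and all deviations,
\[
\E\Big[\sup_{t\leq T}\|P_h\nu^N_t-\wt\nu^N_t\|_{-1}^2+\int_0^T\|P_h\nu^N_t-\wt\nu^N_t\|_2^2\,dt\Big]\leq C\sqrt h.
\]
In particular, $\E\sup_{t\leq T}{\bf d}_1(m^N_t,\wt m^N_t)\leq Ch^{1/4}$.
\end{proposition}

\begin{proof}
Let $w=P_h\nu^N-\wt\nu^N$. Taking $\varphi=g_h(\cdot-y)$ in \eqref{ito}, we find
\[
dw_t=\big(\Delta w_t-\dv(\wt\beta_tw_t)\big)dt+dM_t,
\]
where $M$ is a martingale. We have $\|Dg_h\|_{-1}^2+\|g_h\|_{-1}^2\leq C\|g_h\|_2^2\leq Ch^{-d/2}$, and the $W^i$ are independent. Hence the quadratic variation of $M$ in $H^{-1}$ satisfies
\[
\E\langle M\rangle_T\leq\frac{C}{N^2h^{d/2}}\sum_i\int_0^T\E(\zeta^i_t)^2dt\leq\frac C{Nh^{d/2}}.
\]
Since the initial positions are independent, $\E\|w_0\|_{-1}^2\leq C(Nh^{d/2})^{-1}+Ch$.

We now make the computation of \cite{CJS}. Since $\Delta w^*=w^*-w$ and $\|Dw^*\|_2\leq\|w\|_{-1}$,
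\[
\int w\,\Delta w^*+\int w\,\wt\beta\cdot Dw^*\leq-\|w\|_2^2+\|w\|_{-1}^2+R\|w\|_2\|w\|_{-1}\leq-\frac12\|w\|_2^2+C\|w\|_{-1}^2.
\]
It\^o's formula in the triple $L^2\subset H^{-1}\subset H^{-2}$ therefore gives
\[
\|w_t\|_{-1}^2+\int_0^t\|w_s\|_2^2ds\leq\|w_0\|_{-1}^2+C\int_0^t\|w_s\|_{-1}^2ds+\langle M\rangle_t+2\int_0^t\langle w_s,dM_s\rangle_{-1}.
\]
By the Burkholder-Davis-Gundy inequality, the supremum of the last term over $[0,t]$ has expectation at most $\frac12\E\sup_{s\leq t}\|w_s\|_{-1}^2+C\E\langle M\rangle_t$. Gronwall's lemma and \eqref{hdef} prove the first claim. The second follows from ${\bf d}_1(m^N_t,\wt m^N_t)\leq C\sqrt h+C\|P_hm^N_t-\wt m^N_t\|_{-1}$.
\end{proof}

\section{The local equilibrium property.}\label{sec.local}

We call a Borel function $\Phi(y,\omega)$ an \emph{observable} with constant $K$ if
\[
|\Phi(y,0)|\leq K,\qquad|\Phi(y,\omega)-\Phi(y,\omega')|\leq K|\omega-\omega'|.
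\]
The constants in this section may depend on $K$, and $\lambda>0$ is arbitrary.

\subsection{Independent players.}

\begin{lemma}\label{lem.poisson}
Let $Y^i=y$, and let $(Y^j)_{j\neq i}$ be independent with densities $\pi_j$. For every $r\geq0$,
\[
\big|\E\,\Phi(y,\omega^i(\bm Y))-\Phi_\lambda(y,r)\big|\leq\frac K{\eps^d}\int_{B_\eps(y)}\Big|\frac1N\sum_{j\neq i}\pi_j-r\Big|+\frac K\lambda\sum_{j\neq i}\Big(\int_{B_\eps(y)}\pi_j\Big)^2.
\]
\end{lemma}

\begin{proof}
A Bernoulli and a Poisson variable with the same mean $a$ can be coupled at mean distance $2(e^{-a}-1+a)\leq a^2$. So the restriction of $\delta_{Y^j}$ to $B_\eps(y)$ can be coupled with a Poisson process of intensity $\pi_j$ on this ball, at mean total variation distance at most $(\int_{B_\eps(y)}\pi_j)^2$.

We do this independently for each $j$. The sum is a Poisson process of intensity $\sum_j\pi_j$. It can be coupled with one of constant intensity $Nr$, at mean distance $\int_{B_\eps(y)}|\sum_j\pi_j-Nr|$. After rescaling, the latter process is $\Pi_{\lambda r}$. It remains to note that each point has mass $1/\lambda$ in $\omega^i$.
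\end{proof}

Fix a drift $b$ as in \eqref{kernel}, possibly $b=0$, an observable $\Phi$ and a time $s$. For $t<s$ define
\begin{align*}
\psi^i(t,\bx,y^i)&=\int\Phi(y^i,\omega^i(\by))\prod_{j\neq i}\pi_{t,s}(x^j,y^j)\,dy^j,\\
\phi^i(t,\bx)&=\int\pi_{t,s}(x^i,y)\,\psi^i(t,\bx,y)\,dy.
\end{align*}
Thus $\phi^i$ is the expected value of the observable at time $s$ when all players use the drift $b$. The function $\psi^i$ does not depend on $x^i$, so \eqref{kernel} gives
\begin{equation}\label{phipsi}
|\phi^i|+\sqrt\tau\,|D_{x^i}\phi^i|\leq C\int k_\tau(x^i-y)|\psi^i(t,\bx,y)|\,dy.
\end{equation}
Here and below, $\tau=s-t$ and $\sigma=\tau\vee\eps^2$.

\begin{lemma}\label{lem.phi}
We have
\begin{align}
|\phi^i|+\sqrt\tau\,|D_{x^i}\phi^i|&\leq C+\frac CN\sum_{j\neq i}k_\sigma(x^i-x^j),\label{diag}\\
\sqrt\tau\,|D_{x^j}\phi^i|&\leq\frac CNk_\sigma(x^i-x^j)\qquad(j\neq i).\label{offdiag}
\end{align}
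If $\tau\geq\eps^2$ and $\varrho=\frac1N\sum_{j=1}^N\pi_{t,s}(x^j,\cdot)$, then
\begin{equation}\label{psiapprox}
\big|\psi^i(t,\bx,y)-\Phi_\lambda(y,\varrho(y))\big|\leq C\osc_{B_\eps(y)}\varrho+\frac{C\eps^d}{\tau^{d/2}}\cdot\frac1N\sum_jk_\tau(x^j-y)+\frac C{N\tau^{d/2}}.
\end{equation}
\end{lemma}

\begin{proof}
From $|\Phi|\leq K(1+|\omega|)$ and \eqref{gauss} we get $|\psi^i|\leq C+\frac CN\sum_{j\neq i}k_\sigma(x^j-y)$. Together with \eqref{phipsi}, this gives \eqref{diag}.

Since $\int D_x\pi_{t,s}(x,y)dy=0$, in the formula for $D_{x^j}\phi^i$ we may subtract from $\Phi(y^i,\omega^i(\by))$ its value when player $j$ is deleted. The difference is at most $K\lambda^{-1}1_{|y^i-y^j|<\eps}$, so \eqref{offdiag} follows from \eqref{kernel} and \eqref{gauss}.

Finally, \eqref{psiapprox} is Lemma \ref{lem.poisson} with $r=\varrho(y)$. Indeed, $\int_{B_\eps(y)}\pi_{t,s}(x^j,\cdot)\leq C\eps^dk_\tau(x^j-y)$, and the term $j=i$ of $\varrho$ is at most $C/(N\tau^{d/2})$.
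\end{proof}

\subsection{Controlled players.}
The function $\phi^i$ solves the backward equation of $N$ independent diffusions with drift $b$. For any profile $\balpha$ and any $t_0<s$, It\^o's formula therefore gives
\begin{equation}\label{expand}
\E\big[\Phi(X^i_s,\omega^i_s)\,\big|\,\cF_{t_0}\big]=\phi^i(t_0,\bX_{t_0})+\E\Big[\int_{t_0}^s\sum_{j}\big(\alpha^j_t-b(t,X^j_t)\big)\cdot D_{x^j}\phi^i(t,\bX_t)\,dt\,\Big|\,\cF_{t_0}\Big].
\end{equation}
To justify the passage to the endpoint $s$, note that $\Phi(x^i,\omega^i(\bx))$ is bounded for fixed $N$ and $\eps$. Moreover, by Girsanov's theorem, the law of $\bX_s$ given $\cF_t$ is within $C\sqrt{N(s-t)}$ of $\bigotimes_j\pi_{t,s}(X^j_t,\cdot)$ in total variation. By conditioning, \eqref{expand} remains true when $\Phi$ is random and $\cF_{t_0}$-measurable, with a deterministic constant $K$.

\begin{proposition}\label{prop.local}
Let $h$ be given by \eqref{hdef}, let $s\in[h,T]$, and let $\Phi$ be an $\cF_{s-h}$-measurable observable. For all profiles and all deviations,
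\[
\E\bigg|\E\Big[\avg\zeta^i_s\Phi(X^i_s,\omega^i_s)\,\Big|\,\cF_{s-h}\Big]-\int\Phi_\lambda\big(y,P_hm^N_{s-h}(y)\big)P_h\nu^N_{s-h}(y)\,dy\bigg|\leq C\sqrt h.
\]
\end{proposition}

\begin{proof}
We apply \eqref{expand} under $\bP^i$, with $b=0$ and $t_0=s-h$. By \eqref{marg}, $\E^ik_\sigma(X^i_t-X^j_t)\leq C$ for $j\neq i$ and every $\sigma$. In view of \eqref{diag} and \eqref{offdiag}, the last term of \eqref{expand} is bounded in $L^1(\bP^i)$ by $C\int_0^h\tau^{-1/2}d\tau\leq C\sqrt h$.

In \eqref{psiapprox} we have $\varrho=P_hm^N_{t_0}$, whose oscillation on $B_\eps(y)$ is at most $C\eps h^{-1/2}(k_h*m^N_{t_0})(y)$. We integrate \eqref{psiapprox} against $g_h(X^i_{t_0}-y)$ and use \eqref{marg} and \eqref{hdef}. The result is
\[
\E^i\Big|\E^i\big[\Phi(X^i_s,\omega^i_s)\,\big|\,\cF_{t_0}\big]-\int g_h(X^i_{t_0}-y)\,\Phi_\lambda\big(y,P_hm^N_{t_0}(y)\big)dy\Big|\leq C\sqrt h.
\]
Since $\E[\zeta^i_sZ\,|\,\cF_{t_0}]=\zeta^i_{t_0}\E^i[Z\,|\,\cF_{t_0}]$ for $\cF_s$-measurable $Z$, averaging over $i$ completes the proof.
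\end{proof}

\section{The limit points of the equilibria.}\label{sec.limit}

\subsection{Weak solutions.}
Let $\rho$ be the canonical process on $\cC$ and let $(\cG_t)$ be its filtration. A \emph{field} is a bounded, $(\cG_t)$-progressively measurable function of $(t,x,\rho)$.

\begin{lemma}\label{lem.u}
Let $\bQ$ be a probability measure on $\cK$. Up to null sets, there is a unique field $u$ with bounded gradient such that
\begin{equation}\label{mild}
u_t=\E^{\bQ}\Big[P_{T-t}G-\int_t^TP_{s-t}\,\ov H(\cdot,Du_s,\rho_s)\,ds\,\Big|\,\cG_t\Big].
\end{equation}
If $\nu\in\cK$ solves $\partial_t\nu=\Delta\nu-\dv S$ almost surely for some field $S$, then
\begin{equation}\label{duality}
\E^{\bQ}\int G\,\nu_T=\int u_0\,m_0+\E^{\bQ}\iint\big(\ov H(x,Du,\rho)\,\nu+Du\cdot S\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $|D_p\ov H|\leq R$ and $\|DP_\tau\varphi\|_\infty\leq C\tau^{-1/2}\|\varphi\|_\infty$, and $\rho$ is bounded. The gradient of the right-hand side of \eqref{mild} is thus a contraction in $Du$ for the norm $\sup_te^{-a(T-t)}\|Du_t\|_\infty$, when $a$ is large. This gives existence and uniqueness. The function $u_0$ is deterministic because $\rho_0=m_0$.

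Let $\hat u_t$ be the expression inside the conditional expectation. It solves $\partial_t\hat u+\Delta\hat u=\ov H(x,Du,\rho)$ for each realization. Testing the equation of $\nu$ with it, we get
\[
\int G\,\nu_T=\int\hat u_0\,m_0+\iint\big(\ov H(x,Du,\rho)\,\nu+D\hat u\cdot S\big).
\]
Since $S$ is adapted, $\hat u$ may be replaced by $u$ after taking expectations.
\end{proof}

\begin{definition}\label{def.weak}
A probability measure $\bQ$ on $\cK$ is a \emph{weak solution} of \eqref{mfg} if, with $u$ given by \eqref{mild},
\[
\partial_t\rho=\Delta\rho+\dv\big(\rho\,D_p\ov H(x,Du,\rho)\big)\qquad\bQ\text{-almost surely.}
\]
\end{definition}

This is a PDE form of the weak equilibria of \cite{Lac}.

\subsection{The proof of Theorem \ref{thm.conv}.}
A \emph{test field} is a bounded continuous map $q:[0,T]\times\T^d\times\cC\to\R^d$ such that, for some $h_0>0$, $q(t,\cdot,\rho)$ depends only on the restriction of $\rho$ to $[0,(t-h_0)_+]$. Every $\R^d$-valued field is a limit in $L^1(dt\,dx\,d\bQ)$ of uniformly bounded test fields. To see this, approximate by delayed step processes, approximate their values by continuous functions, and smooth the steps in time.

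Let $\ell=p\cdot D_pH-H$, so that $L(x,-D_pH(x,p,\omega),\omega)=\ell(x,p,\omega)$. Let $\Psi$ be $H$, $\ell$ or a component of $D_pH$, and let $\ov\Psi$ be the limit of $\Psi_{\lambda_N}$. Given a test field $q$, a continuous function $\varphi(s,x)$ and arbitrary deviations, set
\begin{align*}
Z^N_s&=\avg\zeta^i_s\,\varphi(s,X^i_s)\,\Psi\big(X^i_s,q(s,X^i_s,m^N),\omega^i_s\big),\\
\cZ(\rho,\nu)&=\iint\varphi\,\ov\Psi\big(x,q(s,x,\rho),\rho_s(x)\big)\,\nu_s(x).
\end{align*}
The function $\cZ$ is bounded and continuous on $\cK\times\cK$.

\begin{lemma}\label{lem.Z}
The expectation of $\int_0^TZ^N_sds-\cZ(\wt m^N,\wt\nu^N)$ tends to zero. If $\Psi$ is a component of $D_pH$, this variable tends to zero in $L^1$.
\end{lemma}

\begin{proof}
By \eqref{marg}, $\E|Z^N_s|\leq C$, so the interval $[0,h]$ is negligible. For large $N$ we have $h\leq h_0$. Then
\[
\Phi^s(y,\omega)=\varphi(s,y)\Psi(y,q(s,y,m^N),\omega)
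\]
is an $\cF_{s-h}$-measurable observable. By Proposition \ref{prop.local}, up to an error which vanishes in $L^1$,
\[
\int_h^T\E[Z^N_s\,|\,\cF_{s-h}]\,ds\quad\text{equals}\quad\int_h^T\!\!\int\Phi^s_\lambda\big(y,P_hm^N_{s-h}\big)P_h\nu^N_{s-h}\,dy\,ds.
\]
The function $\Phi^s_\lambda$ is Lipschitz in $r$ and bounded at $r=0$. So Proposition \ref{prop.H} and the Cauchy-Schwarz inequality allow us to replace $P_hm^N$ and $P_h\nu^N$ by $\wt m^N$ and $\wt\nu^N$.

These lie in the compact set $\cK$. We may therefore remove the time shift, replace $\Psi_\lambda$ by $\ov\Psi$, and replace $m^N$ by $\wt m^N$ in the argument of $q$. This shows that
\[
\int_h^T\E[Z^N_s\,|\,\cF_{s-h}]\,ds-\cZ(\wt m^N,\wt\nu^N)\to0\quad\text{in }L^1,
\]
which proves the first claim.

If $\Psi$ is bounded, then $\E|Z^N_s|^2\leq C$. The variables $Z^N_s-\E[Z^N_s\,|\,\cF_{s-h}]$ are orthogonal at times which differ by more than $h$. Their time integral is thus $O(\sqrt h)$ in $L^2$, and the second claim follows.
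\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.conv}]
By Proposition \ref{prop.H}, the laws of $m^N$ are tight and have the same limit points as those of $\wt m^N$. Fix a subsequence along which they converge to a measure $\bQ$ on $\cK$. Let $u$ be given by Lemma \ref{lem.u}, and put $\mathcal J_N=\frac1N\sum_iJ^i(\balpha^N)$.

\medskip\noindent\textit{Step 1 - the upper bound on the cost.}
Let $q$ be a test field, and consider the deviations
\[
\beta^i_s=-D_pH\big(X^i_s,q(s,X^i_s,m^N),\omega^i_s\big).
\]
Let $(\rho,\nu)$ be a limit point in law of $(\wt m^N,\wt\nu^N)$. For a fixed smooth $\varphi$, the martingale in \eqref{ito} is $O(N^{-1/2})$ in $L^2$. Proposition \ref{prop.H} and the second part of Lemma \ref{lem.Z} allow us to pass to the limit in the other terms. We obtain
\[
\nu=\mu\big[-D_p\ov H(x,q,\rho)\big].
\]
In particular, $\nu$ is an adapted function of $\rho$, and the limit point is unique.

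The Nash property and the first part of Lemma \ref{lem.Z}, with $\Psi=\ell$, give
\[
\limsup_N\mathcal J_N\leq\lim_N\avg J^i(\beta^i,\balpha^{N,-i})=\E^{\bQ}\Big[\iint\ov\ell(x,q,\rho)\,\nu+\int G\,\nu_T\Big].
\]
By \eqref{duality}, the right-hand side equals
\[
\int u_0\,m_0+\E^{\bQ}\iint\Big(\ov H(x,Du,\rho)-\ov H(x,q,\rho)-D_p\ov H(x,q,\rho)\cdot(Du-q)\Big)\nu.
\]
The last term is at most $C\,\E^{\bQ}\iint|Du-q|$. Letting $q\to Du$, we conclude that
\begin{equation}\label{upper}
\limsup_N\mathcal J_N\leq\int u_0\,m_0.
\end{equation}

\medskip\noindent\textit{Step 2 - the limit of the flux.}
The measures $\frac1N\sum_i\alpha^{N,i}_t\delta_{X^i_t}\,dt$ are dominated by $R\,m^N_t\,dt$. Along a further subsequence they converge in law, jointly with $m^N$. The limit $(\rho,S')$ satisfies $|S'|\leq R\rho$ and $\partial_t\rho=\Delta\rho-\dv S'$.

Let $S$ be a field such that $S_t=\E[S'_t\,|\,\cG_t]$ for almost every $t$. For a smooth function $\varphi(x)$, the equation shows that $t\mapsto\int_0^t\int D\varphi\cdot S'$ is adapted to $(\cG_t)$. Its left derivative is then adapted as well, so $\int D\varphi\cdot S'_t=\int D\varphi\cdot S_t$ for almost every $t$. Hence $\partial_t\rho=\Delta\rho-\dv S$ almost surely.

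\medskip\noindent\textit{Step 3 - identification of the flux.}
Let $q$ be a test field. The inequality $L(x,a,\omega)\geq-a\cdot q-H(x,q,\omega)$ and Lemma \ref{lem.Z}, used with $\Psi=H$ and $\beta^i=\alpha^{N,i}$, give
\[
\liminf_N\mathcal J_N\geq\E^{\bQ}\Big[-\iint\big(q\cdot S+\ov H(x,q,\rho)\,\rho\big)+\int G\,\rho_T\Big].
\]
By approximation this holds for every field $q$. Using \eqref{duality} with $\nu=\rho$, we rewrite it as
\begin{equation}\label{lower}
\liminf_N\mathcal J_N\geq\int u_0\,m_0-\E^{\bQ}\iint\Big((q-Du)\cdot S+\big(\ov H(x,q,\rho)-\ov H(x,Du,\rho)\big)\rho\Big).
\end{equation}
In view of \eqref{upper}, the last expectation is nonnegative for every $q$. We take $q=Du+aq'$, with $q'$ an arbitrary field, and differentiate at $a=0$. This gives $S=-\rho\,D_p\ov H(x,Du,\rho)$, so $\bQ$ is a weak solution.

Finally, \eqref{upper} and \eqref{lower} with $q=Du$ show that $\mathcal J_N\to\int u_0m_0$. The limit does not depend on the further subsequence chosen in Step 2.
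\end{proof}

\subsection{The proof of Theorem \ref{thm.unique}.}
Let $\bQ$ and $\bQ'$ be weak solutions. Realize $(\rho,u)$ and $(\rho',u')$ independently on the product space. By independence, \eqref{mild} and its analogue for $u'$ remain true for the product filtration. Hence \eqref{duality} applies to each of $u,u'$ and each of $\rho,\rho'$.

Write $\ov H$ and $\ov H'$ for the Hamiltonian evaluated at $(x,Du,\rho)$ and at $(x,Du',\rho')$. The alternating sum of the four identities is
\[
\E\iint\Big(\big(\rho\,D_p\ov H-\rho'D_p\ov H'\big)\cdot(Du-Du')-\big(\ov H-\ov H'\big)(\rho-\rho')\Big)=0.
\]
By \eqref{LL}, $\rho=\rho'$ almost surely. Since they are independent, $\bQ$ and $\bQ'$ are the same Dirac mass. Existence and convergence now follow from Theorem \ref{thm.conv}.\qed

\section{The rate of convergence.}\label{sec.rate}

Until Subsection \ref{subsec.ex} we work under the hypotheses of Theorem \ref{thm.rate}. In particular, $\lambda\geq1$.

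\subsection{Expansion around the mean field equilibrium.}
We first record the regularity of the limit. For $m\in\cK$, the function $f(x,m_t(x))$ is bounded in a H\"older space. Duhamel's formula bounds the gradient of the solution $u$ of the first equation in \eqref{mfg}, and Schauder estimates then bound $u$ in $C^{1+a/2,2+a}$ for some $a>0$. Schauder's fixed point theorem on $\cK$ provides a solution $(u,m)$, which is unique by the argument of \cite{LL}.

The feedback $b$ is H\"older continuous, and Lipschitz in $x$, so \eqref{kernel} holds. Duhamel's formula for $\partial_tm=\Delta m-b\cdot Dm-m\dv b$ shows that $m$ is Lipschitz in $x$, uniformly in time. These bounds depend on $f$ only through $C_f$.

Let $\balpha$ be a $\delta$-Nash equilibrium. We use the deviations $\beta^i_t=b(t,X^i_t)$. For a family $Z=(Z^i)$ of random variables, put $[Z]_n=(\frac1N\sum_i\E|Z^i|^n)^{1/n}$. Set
\[
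\gamma^i_t=\alpha^i_t-b(t,X^i_t),\qquad e_t=[\gamma_t]_2,\qquad\cE=\int_0^Te_t^2\,dt,\qquad\kappa_\tau=\min\big\{1,(\eps^2/\tau)^{d/4}\big\}.
\]
For $t<s$, we also set
\[
\varrho_{t,s}=\frac1N\sum_j\pi_{t,s}(X^j_t,\cdot),\qquad\hat\varrho_{t,s}=\frac1N\sum_j\zeta^j_t\,\pi_{t,s}(X^j_t,\cdot).
\]
The second of these is close to $m_s$, whatever the equilibrium.

\begin{lemma}\label{lem.fourth}
If $\tau=s-t\geq\eps^2/2$, then $\E|\hat\varrho_{t,s}(y)-m_s(y)|^4\leq C\kappa_\tau^4$ for every $y$.
\end{lemma}

\begin{proof}
Note that $(N\tau^{d/2})^{-1}\leq C\kappa_\tau^2\leq C$. By \eqref{ito} with $\varphi=\pi_{\cdot,s}(\cdot,y)$, the process $t\mapsto\hat\varrho_{t,s}(y)$ is a martingale.

At time $0$ it is an average of $N$ independent nonnegative variables, bounded by $C\tau^{-d/2}$ and with mean $m_s(y)\leq C$. Its fourth central moment is therefore at most $C(N\tau^{d/2})^{-2}$.

By \eqref{kernel}, its quadratic variation at time $t$ is at most
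\[
\frac CN\int_0^t(s-t')^{-1-d/2}\,\frac1N\sum_j(\zeta^j_{t'})^2k_{s-t'}(X^j_{t'}-y)\,dt'.
\]
Lemma \ref{lem.moments} bounds the $L^2$ norm of this quantity by $C(N\tau^{d/2})^{-1}$. We conclude with the Burkholder-Davis-Gundy inequality.
\end{proof}

From now on, $\phi^i$ and $\psi^i$ are the functions of Section \ref{sec.local} for the drift $b$ and the observable
\[
\Phi(y,\omega)=F(y,\omega)-f(y,m_s(y)).
\]
They are evaluated at $(t,\bX_t)$. Define
\[
\Theta_{t,s}(y)=f(y,\varrho_{t,s}(y))-f(y,m_s(y)),\qquad Q^i=\frac1N\sum_j|\zeta^j_t-1|\,k_\sigma(X^i_t-X^j_t).
\]

\begin{lemma}\label{lem.refined}
For each $t<s$ there are variables $U^i\geq0$, with $[U]_3\leq C(\eps+\eta+\kappa_\tau)$, such that
\begin{equation}\label{ref1}
|\phi^i|+\sqrt\tau\,|D_{x^i}\phi^i|\leq CQ^i+U^i
\end{equation}
and, if $\tau\geq\eps^2$,
\begin{equation}\label{ref2}
\Big|\phi^i-\int\pi_{t,s}(X^i_t,y)\,\Theta_{t,s}(y)\,dy\Big|\leq\frac{C\eps}{\sqrt\tau}\,Q^i+U^i.
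\end{equation}
\end{lemma}

\begin{proof}
If $\tau<\eps^2$, then $\kappa_\tau=1$, and \eqref{ref1} follows from \eqref{diag} and Lemma \ref{lem.moments}.

Let $\tau\geq\eps^2$, and put $t'=(t+s)/2$ and $w=\varrho_{t,t'}-m_{t'}$. By the semigroup property,
\[
\varrho_{t,s}-m_s=\int\pi_{t',s}(x,\cdot)\,w(x)\,dx.
\]
Since $m_s$ is Lipschitz, \eqref{kernel} and \eqref{gauss} give
\[
|\Theta_{t,s}(y)|\leq C(k_\tau*|w|)(y),\qquad\osc_{B_\eps(y)}\varrho_{t,s}\leq C\eps+\frac{C\eps}{\sqrt\tau}(k_\tau*|w|)(y).
\]
Then \eqref{psiapprox} and the definition of $\eta$ yield
\[
|\psi^i-\Theta_{t,s}|\leq\frac{C\eps}{\sqrt\tau}\,k_\tau*|w|+C(\eps+\eta+\kappa_\tau)\big(1+k_\tau*m^N_t\big).
\]
We integrate these bounds against $k_\tau(X^i_t-y)$ and recall \eqref{phipsi}. With $\hat w=\hat\varrho_{t,t'}-m_{t'}$, we also have
\[
|w|\leq|\hat w|+\frac CN\sum_j|\zeta^j_t-1|\,k_\tau(X^j_t-\cdot).
\]
This proves \eqref{ref1} and \eqref{ref2} with
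\[
U^i=C(\eps+\eta+\kappa_\tau)\big(1+(k_\tau*m^N_t)(X^i_t)\big)+C(k_\tau*|\hat w|)(X^i_t).
\]
The first term is controlled by Lemma \ref{lem.moments}. For the second, the inequalities of Jensen and H\"older, together with Lemmas \ref{lem.fourth} and \ref{lem.moments}, give
\[
\avg\E(k_\tau*|\hat w|)^3(X^i_t)\leq\int\E\big[|\hat w|^3\,k_\tau*m^N_t\big]\,dy\leq C\kappa_\tau^3.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem \ref{thm.rate}.}
In place of \eqref{hdef}, we now choose
\[
\theta=\min\Big\{\frac18,\frac{\vartheta}{2d}\Big\},\qquad h=\eps^{8\theta},\qquad\Lambda=\eps+\eta+\kappa_h.
\]
Then $\kappa_h=\eps^{d/2-2d\theta}\leq\eps^{d/2-\vartheta}$, and
\begin{equation}\label{scales}
\frac\eps{\sqrt h}\leq\sqrt h,\qquad\int_0^h\frac{\kappa_\tau}{\sqrt\tau}\,d\tau\leq C\big(\eps+\eps^{d/2}|\log\eps|\big)\leq C\Lambda.
\end{equation}

\medskip\noindent\textit{Step 1 - using the Nash property.}
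Let $\cR^i_s=F(X^i_s,\omega^i_s)-f(X^i_s,m_s(X^i_s))$. Let $L_0$ be the Lagrangian associated with $H_0$, and set
\[
\Gamma^i=\int_0^T\big(L_0(X^i_t,\alpha^i_t)+\alpha^i_t\cdot Du+H_0(X^i_t,Du)\big)dt,
\]
where $Du$ is evaluated at $(t,X^i_t)$. Since $D_pH_0$ is locally Lipschitz, the integrand is at least $\sup_{|q|\leq1}\{-\gamma^i_t\cdot q-C|q|^2\}$. As $|\gamma^i_t|\leq2R$, it follows that $\Gamma^i\geq0$ and $[\Gamma]_1\geq c\,\cE$ for some $c>0$.

It\^o's formula for $u(t,X^i_t)$ gives
\begin{equation}\label{verif}
V^i=u(0,X^i_0)+\E\Big[\Gamma^i+\int_0^T\cR^i_s\,ds\,\Big|\,\cF_0\Big].
\end{equation}
Under $\bP^i$, the same computation gives $J^i(\beta^i,\balpha^{-i})=\E u(0,X^i_0)+\E\int_0^T\zeta^i_s\cR^i_sds$. Therefore
\begin{equation}\label{nashineq}
c\,\cE\leq[\Gamma]_1\leq\delta+\int_0^T\avg\E\big[(\zeta^i_s-1)\cR^i_s\big]ds.
\end{equation}

\medskip\noindent\textit{Step 2 - estimates on the weights.}
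We have $\E\zeta^i_t=1$ and $2(1-\sqrt\zeta)\leq-\log\zeta$. Hence
\[
\E\big(\sqrt{\zeta^i_t}-1\big)^2\leq-\E\log\zeta^i_t\leq\frac14\E\int_0^T|\gamma^i_s|^2ds.
\]
Writing $\zeta-1=(\sqrt\zeta-1)(\sqrt\zeta+1)$ and using H\"older's inequality, we get
\begin{equation}\label{hell}
[\zeta_t-1]_{3/2}\leq C\sqrt{\cE}.
\end{equation}

For two families $Z$ and $Z'$, define
\[
\cB(Z,Z')=\frac1{N^2}\sum_{i,j}\E\big[|Z^i||Z'^j|\,k_\sigma(X^i_t-X^j_t)\big].
\]
The variables $A^i=(k_\sigma*m^N_t)(X^i_t)$ have bounded moments by Lemma \ref{lem.moments}. The Cauchy-Schwarz inequality gives $\cB(Z,Z')\leq[Z\sqrt A]_2[Z'\sqrt A]_2$. For any nonnegative family $A'$, H\"older's inequality gives
\[
[Z^2A']_1\leq[Z^2]_1^{1-\theta}\,\big[Z^2(A')^{1/\theta}\big]_1^{\theta}.
\]
We apply this to $Z=\gamma_t$ with $A'=A$, and to $Z=\sqrt{\zeta_t}-1$ with $A'=(\sqrt{\zeta_t}+1)^2A$. In both cases the last factor is bounded. Since also $\cB(1,Z)=[ZA]_1$, we obtain
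\begin{equation}\label{bil}
\begin{gathered}
\cB(\gamma_t,\zeta_t-1)\leq C\big(e_t\sqrt\cE\big)^{1-\theta},\qquad\cB(\zeta_t-1,\zeta_t-1)\leq C\cE^{1-\theta},\\
\cB(1,Z)\leq C[Z]_{3/2}.
\end{gathered}
\end{equation}

\medskip\noindent\textit{Step 3 - going back in time by $h$.}
Let $s_h=(s-h)_+$. We apply \eqref{expand} with $t_0=s_h$, under $\bP^i$ and under $\bP$, and subtract. Player $i$ has drift $b$ under $\bP^i$, so
\begin{equation}\label{back}
\begin{split}
\E\big[(\zeta^i_s-1)\cR^i_s\big]&=\E\big[(\zeta^i_{s_h}-1)\phi^i(s_h,\bX_{s_h})\big]\\
&\quad+\E\int_{s_h}^s\Big((\zeta^i_t-1)\sum_{j\neq i}\gamma^j_t\cdot D_{x^j}\phi^i-\gamma^i_t\cdot D_{x^i}\phi^i\Big)dt.
\end{split}
\end{equation}
By \eqref{offdiag}, \eqref{ref1} and \eqref{bil}, the expectation of the integrand, averaged over $i$, is at most
\[
\frac C{\sqrt\tau}\Big(\cB(\gamma_t,\zeta_t-1)+e_t[U]_2\Big)\leq\frac C{\sqrt\tau}\Big(\big(e_t\sqrt\cE\big)^{1-\theta}+e_t(\eps+\eta+\kappa_\tau)\Big).
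\]
We integrate over $t\in[0,T]$ and $\tau\in[0,h]$, and use \eqref{scales}. The second line of \eqref{back} then contributes to \eqref{nashineq} at most
\begin{equation}\label{err}
C\sqrt h\,\cE^{1-\theta}+C\Lambda\sqrt\cE.
\end{equation}

\medskip\noindent\textit{Step 4 - using monotonicity.}
The first term on the right of \eqref{back} vanishes when $s\leq h$, because $\zeta^i_0=1$. Let $s>h$ and $t=s-h$. By \eqref{ref2}, \eqref{scales}, \eqref{hell} and \eqref{bil}, its average over $i$ differs by at most \eqref{err} from
\[
\E\int\Theta_{t,s}\,(\hat\varrho_{t,s}-\varrho_{t,s})\,dy.
\]
Since $f$ is nondecreasing and Lipschitz in $r$, we have $\Theta_{t,s}(\varrho_{t,s}-m_s)\geq\Theta_{t,s}^2/C_f$. It follows that
\[
\Theta_{t,s}\,(\hat\varrho_{t,s}-\varrho_{t,s})\leq\Theta_{t,s}\,(\hat\varrho_{t,s}-m_s)-\frac{\Theta_{t,s}^2}{C_f}\leq\frac{C_f}4|\hat\varrho_{t,s}-m_s|^2.
\]
By Lemma \ref{lem.fourth}, the right-hand side has expectation at most $C\kappa_h^2\leq C\Lambda^2$.

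We return to \eqref{nashineq}. Since $\sqrt h\,\cE^{1-\theta}\leq\eps^{2\theta}(\cE+\eps^2)$, we have proved that
\[
c\,\cE\leq[\Gamma]_1\leq\delta+C\eps^{2\theta}\cE+C\Lambda\sqrt\cE+C\Lambda^2.
\]
If $\eps$ is below a constant $\eps_0>0$, the terms containing $\cE$ on the right can be absorbed. If $\eps\geq\eps_0$, we use $\cE\leq4R^2T$ and $\Lambda\geq\eps_0$ instead. In both cases,
\begin{equation}\label{final}
\cE+[\Gamma]_1\leq C(\delta+\Lambda^2).
\end{equation}

\medskip\noindent\textit{Step 5 - the values.}
We use \eqref{expand} once more under $\bP$. By \eqref{offdiag}, \eqref{ref1}, \eqref{hell}, the last bound in \eqref{bil}, and $|\gamma^i|\leq2R$,
\[
\avg\E\big|\E[\cR^i_s\,|\,\cF_{s_h}]\big|\leq C\big(\sqrt\cE+\eps+\eta+\kappa_{s\wedge h}\big)+C\int_{s_h}^s\frac{e_t+\sqrt\cE+\eps+\eta+\kappa_\tau}{\sqrt\tau}\,dt.
\]
By \eqref{scales}, the integral of the right-hand side over $s\in[0,T]$ is at most $C(\sqrt\cE+\Lambda)$. Combining this with \eqref{verif} and \eqref{final}, we find
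\[
\avg\E\big|V^i-u(0,X^i_0)\big|\leq C\big(\sqrt\delta+\Lambda+\Lambda^2\big).
\]
Finally, $\Lambda\leq C$ by \eqref{A1} and \eqref{fass}. This completes the proof.\qed

\subsection{Two examples.}\label{subsec.ex}

\begin{example}[The rate $\eps$ is optimal for the values]\label{ex.rate}
Take $H_0=0$, so that the only control of finite cost is zero. Let
\[
G=0,\qquad m_0=1+\tfrac12\sin(2\pi x_1),\qquad F(x,\omega)=\cos(2\pi x_1)\int z_1\,\omega(dz).
\]
Then $F_\lambda=0$, so we may take $f=0$, $\eta=0$, $u=0$ and $m_t=P_tm_0$. The players are independent. As $\eps\to0$ with $N\eps^d\geq1$,
\[
\E V^i=\frac{N-1}N\iint\cos(2\pi x_1)\,m_t(x)\int_Bz_1\,m_t(x+\eps z)\,dz=c\,\eps+o(\eps),
\]
where $c=\frac\pi2\int_Bz_1^2dz\int_0^Te^{-4\pi^2t}dt>0$.
\end{example}

\begin{example}[The bound on $D_pH$ cannot be removed]\label{ex.folk}
Let $L=\frac14|a|^2+\omega(B)$ for $a\in\R^d$, and allow all controls of finite energy. Take $G=0$, $m_0=1$, $\eps_N\to0$ and $\lambda_N\to\infty$. The solution of \eqref{mfg} is $m=1$, $u=|B|(T-t)$. We construct equilibria with a different limiting cost, using a trigger strategy as in the folk theorem.

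Say that a player \emph{passes} if the first coordinate of its displacement over $[0,T/2]$ is positive. Until time $T/2$, each player uses the Doob drift which conditions it to pass. The energy of this drift is $\log2$. After $T/2$ nobody uses a control, unless some player has failed. In that case the others move at speed $K_N$ towards the failing player of lowest index. Under this profile everybody passes and the positions are independent and uniform, so
\[
J^i=\log2+|B|T(1-1/N).
\]

Let $\bP^0$ be the law obtained when player $i$ switches to the zero control. The energy of a deviation is at least its entropy relative to $\bP^0$. By the Gibbs variational inequality, every deviation therefore costs at least
\[
-\log\E^0e^{-I},\qquad I=\int_0^T\omega^i_t(B)\,dt.
\]
Under $\bP^0$, player $i$ passes with probability $1/2$. On that event $I\to|B|T$ in probability, by the law of large numbers. On the complement, if $K_N$ is large enough, then $I\geq T\eps_N^{-d}/4$ with conditional probability tending to one. Thus $-\log\E^0e^{-I}\to\log2+|B|T$.

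These profiles are therefore $o(1)$-Nash equilibria, and their cost converges to $\int u_0m_0+\log2$.
\end{example}

\end{document}
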